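\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Generic regularity for fully nonlinear parabolic obstacle problems]{Generic regularity for fully nonlinear parabolic obstacle problems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Free boundary, fully nonlinear diffusion, obstacle problem, singular times.}
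\subjclass[2020]{35R35, 35K55, 35B44, 35B65.}

\begin{abstract}
We consider strictly time-monotone solutions to the parabolic obstacle problem for a smooth, convex, uniformly elliptic operator. We prove that, in every space dimension, the set of times at which the free boundary has a singular point has Hausdorff dimension zero. In particular, the free boundary is $C^\infty$ at almost every time. This answers a question of Audrito and Kukuljan. The proof combines the maximum principle with the Yomdin--Gromov reparametrization lemma, and uses no frequency or energy monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}

After an integration in time, the melting of ice is described by the parabolic obstacle problem
\[
\partial_tu-\Delta u=-\chi_{\{u>0\}},\qquad u\ge0,\qquad \partial_tu>0\ \text{ in }\{u>0\}.
\]
By the work of Caffarelli \cite{Caf77} and Kinderlehrer and Nirenberg \cite{KN77}, the free boundary $\partial\{u>0\}$ is smooth outside a closed set of \emph{singular points}. Such points do occur: a piece of ice disappears, a neck breaks, or a hole opens in a thin sheet. At a given time they may even fill a hypersurface. However, one expects them to be rare in time:
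\[
\text{Is the free boundary smooth at almost every time?}
\]
This is the parabolic counterpart of Schaeffer's conjecture \cite{Sch74} for the elliptic obstacle problem, on which see \cite{Mon03,FRS20,Kim26}.

For the heat operator, the singular set was studied in \cite{Bla06,LM15}. Figalli, Ros-Oton and Serra \cite{FRS24} proved that its parabolic dimension is at most $n-1$, and that the set of singular times has dimension $0$ if $n=2$ and at most $1/2$ if $n=3$. G.~Colombo \cite{Col25} obtained smoothness at almost every time for $n=4$. Mart\'inez and Ros-Oton \cite{MR26} extended the bound $n-1$ to general obstacles. Carducci, R.~Colombo and Torres-Latorre \cite{CCT26} treated the thin Stefan problem. They also observed that in the classical problem Sard's theorem takes care of the top stratum in all dimensions, so that the obstruction lies in the lower strata. All of these works on the singular set rely on monotonicity formulas.

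Here we consider fully nonlinear diffusions, for which such formulas are not available:
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu-F(D^2u,x)=f(x)\chi_{\{u>0\}},\quad u\ge0,\quad \partial_tu\ge0&\text{in }Q_1\subset\R^{n+1},\\
\partial_tu>0&\text{in }\{u>0\}.
\end{cases}
\end{equation}
We assume that
\begin{equation}\label{eq:ass1}
F,f\in C^\infty,\qquad F\text{ is uniformly elliptic},\qquad F(0,x)=0,\qquad f\le-c_\circ<0,
\end{equation}
and that for each $R>0$ there is $C_R$ such that
\begin{equation}\label{eq:ass2}
(M,x)\mapsto F(M,x)+C_R|x|^2\quad\text{is convex for }\|M\|\le R.
\end{equation}
Condition \eqref{eq:ass2} holds if $F$ is convex and independent of $x$. It also holds for the operators $F(M,x)=\tilde F(M+D^2\varphi(x))-\tilde F(D^2\varphi(x))$ produced by a convex $\tilde F$ and a smooth obstacle $\varphi$.

The singular set of the elliptic fully nonlinear problem was analysed by Savin and Yu \cite{SY23}. For \eqref{eq:main}, following earlier work of Figalli and Shahgholian \cite{FS15}, Audrito and Kukuljan \cite{AK23} proved that the free boundary is $C^\infty$ near regular points. For $F$ independent of $x$, they covered the singular set by Lipschitz manifolds of dimension $n-1$, and deduced that almost every time slice of it has dimension at most $n-2$. They asked whether the free boundary is generically smooth, that is, whether almost every such slice is empty.

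\subsection{General strategy and main results}
We show that the answer is yes in all dimensions, with an exceptional set of dimension zero.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $u$ solve \eqref{eq:main} with $F,f$ satisfying \eqref{eq:ass1}--\eqref{eq:ass2}. Then the set of singular times
\[
\mathcal S:=\{t:\ (x,t)\text{ is a singular point for some }x\}
\]
has Hausdorff dimension zero, and in fact packing dimension zero. For every $t\notin\mathcal S$, the set $\partial\{u(\cdot,t)>0\}$ is a $C^\infty$ hypersurface.
\end{thm}

Applying the theorem to $u=v-\varphi$ gives the following formulation.

\begin{cor}
Let $\tilde F$ be smooth, convex and uniformly elliptic, and let $\varphi\in C^\infty$ satisfy $\tilde F(D^2\varphi)<0$. If $\min\{\partial_tv-\tilde F(D^2v),\,v-\varphi\}=0$ and $\partial_tv>0$ in $\{v>\varphi\}$, then $\partial\{v(\cdot,t)>\varphi\}$ is $C^\infty$ for all $t$ outside a set of Hausdorff dimension zero.
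\end{cor}

Strict monotonicity cannot be dropped, since a stationary solution may be singular at all times. We do not treat $x$-dependence beyond \eqref{eq:ass2}.

The free boundary is the graph of a semiconcave function $t=\tau(x)$, and the singular points are critical points of $\tau$. Thus Theorem \ref{thm:main} is a Sard theorem. In low dimensions such a statement follows by comparing the size of the singular set with a bound like $|t-t'|\le C|x-x'|^2$. In high dimensions one has to locate the singular times in a ball of radius $r$ with precision $r^q$, for every $q$, although $\tau$ is far from smooth. We proceed in three steps.

\smallskip
$\bullet$ \emph{A dichotomy.} At a singular point, the contact set either concentrates at all small scales near a subspace of codimension two (\emph{thin points}), or fills a hyperplane in the past (\emph{slab points}). For the heat operator this corresponds to the frequency gap of \cite{Col25}. Our substitute for the frequency is the infimum over $Q_\rho^-$ of $S(D^2u)/\partial_tu$, where $S$ is the sum of the $n-1$ smallest eigenvalues.

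$\bullet$ \emph{Slab points.} The two faces of the slab evolve independently, up to errors smaller than any power of the scale. Hence the singular times are almost critical values of a smooth function. The idea of decoupling the two faces comes from \cite{FRS24}, but our proof is different.

$\bullet$ \emph{Thin points.} Here we construct no expansion at all. We cover the singular set by charts $\psi$ such that the translates $u(\psi(s)+\cdot)$ depend smoothly on $s$, uniformly at a given scale, and then we lower the scale. Only affine functions of $x$ are unstable for the linearized equation. They are finitely many modes, and we control them by reparametrizing the charts as in Yomdin's proof of the entropy conjecture \cite{Yom87,Gro87}. The number of charts grows more slowly than any power of the scale, while $t$ becomes almost constant on each chart. The nonlinear terms are handled by a nearly scale-invariant estimate for the regular free boundary in the past of a thin point.

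\subsection{Structure of the paper}
Sections \ref{sec:not} and \ref{sec:prel} contain notation and known tools. In Section \ref{sec:semi} we prove semi-convexity and doubling estimates, and in Section \ref{sec:class} the dichotomy. Section \ref{sec:slab} deals with slab points. In Section \ref{sec:reg} we study the free boundary near a thin point. Section \ref{sec:thin} contains the reparametrization argument and the proof of Theorem \ref{thm:main}. The appendix recalls the proof of Yomdin's lemma.

\section{Notations and definitions}\label{sec:not}

\subsection{Notations}
We write $z=(x,t)$ and
\begin{gather*}
Q_\rho(z)=B_\rho(x)\times(t-\rho^2,t+\rho^2),\qquad Q^-_\rho(z)=B_\rho(x)\times(t-\rho^2,t],\qquad \|v\|_\rho=\sup_{Q_\rho}|v|,\\
\Omega=\{u>0\},\qquad\Lambda=\{u=0\},\qquad\Lambda_t=\{x:u(x,t)=0\},\qquad\Gamma=\partial\Omega,\\
\theta=\partial_tu,\qquad G(M,x)=F(M,x)+f(x),\qquad L=\partial_t-G_{ij}(D^2u,x)\partial_{ij}.
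\end{gather*}
The symbols $\nabla$ and $D^2$ refer to space. By $\DD^k$ we denote any derivative of parabolic order $k$, where $\partial_t$ counts twice. We work in a small neighbourhood of a free boundary point, and constants may depend on $u,F,f$ and this neighbourhood. When a singular point is fixed, we translate it to the origin, and constants may depend on it too.

\subsection{Definitions}
Solutions are understood as in \cite{AK23}: they are locally in $W^{2,1}_p$ for all $p<\infty$ and satisfy the equation a.e. A \emph{subsolution with source $b$} is a viscosity solution of $\partial_tw-\mathcal M^+(D^2w)\le b$, where $\mathcal M^+$ is the Pucci operator.

A \emph{half-space solution} at $x_0$ is a function $c\,(x\cdot\nu)_+^2$ with $|\nu|=1$ and $G(2c\,\nu\otimes\nu,x_0)=0$. We say that $u$ is \emph{$\delta$-flat at $z_0$ at scale $\ell$} if $u(z_0+\cdot)$ is within $\delta\ell^2$ of such a function in $Q_\ell$. A point of $\Gamma$ is \emph{regular} if some blow-up there has a contact set with non-empty interior, and \emph{singular} otherwise.

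\begin{defi}
A set $E\subset\R^{n+1}$ has \emph{property $(C_q)$} if for every $z_0\in E$ and every $r$ small enough (depending on $z_0$), the set $\{t\le t_0:\ z=(x,t)\in E,\ |z-z_0|\le r\}$ can be covered by $r^{-2}$ intervals of length $r^q$.
\end{defi}

\section{Preliminaries}\label{sec:prel}

By \cite[Theorem 5.1, Lemma 5.4, Proposition 6.1]{AK23} we have $|D^2u|+\theta\le C$ locally, $\theta$ is continuous and vanishes on $\Lambda$, and
\begin{equation}\label{eq:nondeg}
\sup_{B_\rho(x)}u(\cdot,t)\ge c\rho^2\qquad\text{for }(x,t)\in\overline\Omega.
\end{equation}
In $\Omega$ the solution is smooth, by the Evans--Krylov and Schauder estimates. We use the regularity theorem of \cite[Section 8]{AK23} (see also \cite{FS15,KN77}) in the following uniform form, which is what its proof gives. It does not need strict monotonicity.

\begin{thm}\label{thm:flat}
There is $\delta_0>0$ with the following property. Let a solution with $\partial_tu\ge0$ be $\delta_0$-flat at $z$ at a scale $\ell\le\delta_0$, in direction $\nu$. Then, in $Q_{\ell/2}(z)$, the set $\Omega$ is the epigraph in direction $\nu$ of a smooth function $g$, and $u$ is smooth up to the graph. There, $\partial_{\nu\nu}u\ge c$, $|\DD^ku|\le C_k\ell^{2-k}$ and $|\DD^kg|\le C_k\ell^{1-k}$.
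\end{thm}

In particular, $u$ is then $\frac{\delta_0}2$-flat at all scales below $c\ell$ at the points of $\Gamma\cap Q_{\ell/4}(z)$. By interpolation, the flatter $u$ is, the closer it is to a half-space solution in all these norms.

We use the Harnack and weak Harnack inequalities freely, and also the local maximum principle \cite{IS13,Lie96}: a subsolution $w\ge0$ with source $b$ satisfies
\begin{equation}\label{eq:lmp}
\sup_{Q^-_{3R/4}}w\le C\langle w\rangle+CbR^2,\qquad\langle w\rangle:=\Big(\fint_{Q_R^-}w_+^{1/4}\Big)^4.
\end{equation}
Apply \eqref{eq:lmp} to $(w_k-\text{const})_+$ on small cylinders. It follows that if uniformly bounded subsolutions $w_k$, with sources tending to zero, converge a.e.\ to a continuous function, then \emph{their suprema over smaller cylinders converge}.

We also need a tail estimate, which follows by comparison with sums of the functions $e^{\pm kx_i+Ck^2t}$. If $w\le M$ is a subsolution with source $b\geq0$ in $B_R\times(t_1,t_1+\gamma R^2]$, and $w(\cdot,t_1)\le M_0$, where $M,M_0\geq0$, then
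\begin{equation}\label{eq:tail}
w\le M_0+b\gamma R^2+CMe^{-c/\gamma}\qquad\text{in }B_{R/2}\times(t_1,t_1+\gamma R^2].
\end{equation}

For unit vectors $e$, assumptions \eqref{eq:ass1}--\eqref{eq:ass2} give
\begin{equation}\label{eq:eqs}
Lu\le-c_\circ,\qquad L\theta=0,\qquad|L\partial_eu|\le C,\qquad L\partial_{ee}u\ge-C\qquad\text{in }\Omega.
\end{equation}
So $\theta$ and $|\partial_eu|$ are subsolutions across $\Gamma$. The absolute value of the difference of two solutions is a subsolution too; if one of them is translated by $\xi$, the source is $C|\xi|$. Note that $\partial_tu\ge G(D^2u,x)$ a.e. By convexity,
\begin{equation}\label{eq:super}
\partial_t\bar u\ge G(D^2\bar u,x)-b\ \text{ a.e.}\qquad\Longrightarrow\qquad L(\bar u-u)\ge-b\ \text{ in }\Omega.
\end{equation}
By \eqref{eq:ass2} and Jensen's inequality, this applies with $b=C|\xi|^2$ if $\bar u$ is an average of translates of $u$ by vectors of length $|\xi|$ and mean zero.

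The next lemma is a version of Caffarelli's almost positivity lemma \cite{Caf98}; compare \cite[Lemmas 8.2 and 9.1]{AK23} and \cite[Section 3]{SY23}. The centre of the cylinder is arbitrary.

\begin{lem}\label{lem:pos}
There is $\eta_0>0$ with the following property. Let $N>0$, and let $w$ satisfy $Lw\ge-\eta_0N/R^2$ in $\Omega\cap Q_R^-$ and $\liminf w\ge0$ at $\Gamma$. If
\[
\big\langle(Nu/R^2-w)\chi_\Omega\big\rangle\le\eta_0N,
\]
then $w\ge Nu/R^2$ in $\Omega\cap Q^-_{R/2}$.
\end{lem}

\begin{proof}
By \eqref{eq:eqs}, $(Nu/R^2-w)_+\chi_\Omega$ is a subsolution with source $0$. By \eqref{eq:lmp} it is at most $C\eta_0N$ in $Q^-_{3R/4}$. For $z_0\in\Omega\cap Q^-_{R/2}$ consider
\[
w-NR^{-2}\big(u-c|x-x_0|^2-c(t_0-t)\big)\qquad\text{in }\Omega\cap Q^-_{R/4}(z_0).
\]
If $c$ and then $\eta_0$ are small, this is an $L$-supersolution which is non-negative on the parabolic boundary. So it is non-negative at $z_0$.
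\end{proof}

Typically we check the last hypothesis by showing that $w\ge-CN$ everywhere, and that $w\ge Nu/R^2$ outside a set of small relative measure.

Finally we need Yomdin's lemma in the form given by Gromov \cite{Yom87,Gro87}; see the appendix.

\begin{lem}\label{lem:yomdin}
Let $\Phi\in C^K((0,1)^d;\R^l)$ have all its derivatives of order $K$ bounded by $M\ge1$. Then $\{|\Phi|_\infty\le1\}$ is covered by the images of at most $CM^{d/K}$ maps $\phi:(0,1)^d\to(0,1)^d$ with $\|\phi\|_{C^K}\le1$ and $\|\Phi\circ\phi\|_{C^K}\le C$. Here $C=C(d,l,K)$.
\end{lem}

\section{Semi-convexity and doubling estimates}\label{sec:semi}

For the heat operator, estimates close to the following ones are in \cite[Section 3]{FRS24}.

\begin{prop}\label{prop:semi}
Near any point of $\Gamma$ there is $A\ge1$ such that
\[
|\nabla u|\le A\theta,\qquad D^2_{x,t}u\ge-A\theta\,I,\qquad\Lambda=\{t\le\tau(x)\},
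\]
where $\tau$ is Lipschitz and $\tau-A|x|^2$ is concave. If $z_0$ is singular, then
\begin{equation}\label{eq:crit}
\tau(x)\le t_0+A|x-x_0|^2.
\end{equation}
\end{prop}

\begin{proof}
Fix a cylinder $Q_R^-$ such that $Q^-_{R/2}$ is a neighbourhood of the point, and fix $N$ so large that sources of size $C$ are allowed in Lemma \ref{lem:pos}. Let $w=A\theta-\partial_eu$. Since $\theta>0$ in $\Omega$, dominated convergence shows that the lemma applies for large $A$. Thus $|\nabla u|\le A\theta$. Hence $u$ is monotone in a cone of directions around the time axis, and $\Lambda$ is the subgraph of a Lipschitz function $\tau$.

For small $\xi\in\R^{n+1}$ let $\delta^2_\xi u=|\xi|^{-2}(u(\cdot+\xi)+u(\cdot-\xi)-2u)$. This function is non-negative on $\Lambda$, and $L\delta^2_\xi u\ge-C$ by \eqref{eq:super}. Moreover $|\delta^2_\xi u|\le C(t-\tau(x))^{-2}$ in $\Omega$. Indeed, this follows from interior estimates if $|\xi|\le c(t-\tau(x))$, and from the Lipschitz bound on $u$ otherwise. As $(t-\tau(x))^{-1/2}$ is integrable, the same argument applies to $w=A\theta+\delta^2_\xi u$, with $A$ independent of $\xi$. Letting $\xi\to0$ we get $D^2_{x,t}u\ge-A\theta I$ in the sense of distributions.

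Take the point to be the origin. By the chain rule, $(x,s)\mapsto u(x,s+2A(|x|^2+s^2))$ is convex near $0$. So its zero set is $\{s\le\sigma(x)\}$, with $\sigma$ concave and Lipschitz. Then $\tau=\sigma+2A\sigma^2+2A|x|^2$ is semiconcave, and we enlarge $A$.

If \eqref{eq:crit} fails at some point, it fails on a ball. By concavity, $\Lambda_{t_0}$ then contains a cone with vertex $x_0$ and non-empty interior, so $z_0$ is regular.
\end{proof}

A \emph{blow-up sequence} is a sequence $u_k(x,t)=\rho_k^{-2}u(x_k+\rho_kx,t_k+\rho_k^2t)$ with $z_k\in\Gamma$ and $\rho_k\to0$. By Proposition \ref{prop:semi} and the continuity of $\theta$, a subsequence converges to a convex, time-independent global solution. There are two cases \cite[Lemmas 7.3 and 7.4]{AK23}. Either its contact set has non-empty interior, and its blow-ups at $0$ are half-space solutions, or it is a quadratic form $p\ge0$.

In the second case we call $\{p>0\}\times\R$ the \emph{bulk}. On the bulk, and more generally away from the limit of the contact sets, $u_k\to p$ smoothly. There the rescaled operators $L$ converge to an operator $L_\infty$ with constant coefficients.

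\begin{lem}\label{lem:thick}
There is $c>0$ with the following property. If $z\in\Gamma$, $\ell\le c$, and $\Lambda_t\cap B_\ell(x)$ contains a ball of radius $\ell/4$, then $u$ is $\delta_0$-flat at $z$ at some scale in $[c\ell,\ell]$.
\end{lem}

\begin{proof}
Counterexamples with $c=1/k$ form a blow-up sequence whose limit falls into the first case above. Hence a fixed multiple of $\ell_k$ is a flat scale for large $k$, a contradiction.
\end{proof}

Now let the origin be singular. Fix $c_1>0$ so small that, for all possible limits $p$, each component of $\{p>0\}$ meets $\{p\ge2c_1\}\cap B_1$. Set
\[
\omega(\rho)=\|\theta\|_\rho,\qquad\omega_*(\rho)=\max\{\theta(x,-\rho^2):\ |x|\le\rho,\ u(x,-\rho^2)\ge c_1\rho^2\}.
\]

\begin{lem}\label{lem:doubling}
For small $\rho$ we have $c\rho\le\omega(\rho)\le C\omega_*(\rho/2)\le C\omega(\rho/2)$.
\end{lem}

\begin{proof}
From $|\nabla u|\le A\theta$ we get $\omega_*(\rho)\ge c\rho$. Harnack chains in the bulk give $\omega_*(s\rho)\le C\omega_*(\rho)$ for $s\in[2,4]$. So there is $k\ge2$ such that $\omega_*(J\rho)\le\frac12J^k\omega_*(\rho)$ for all large $J$, as long as $J\rho$ is small. By \eqref{eq:tail},
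\[
\omega(\rho)\le\sup_{B_{J\rho}}\theta(\cdot,-\rho^2)+Ce^{-cJ^2}\omega(J\rho).
\]
We estimate the supremum by \eqref{eq:lmp}. In rescaled variables, the set $\{p<\vep\}$ has small measure, uniformly in $p$. On its complement, $\theta\le C_{J,\vep}\,\omega_*(\rho/2)$ by the Harnack inequality. Choosing $J$ large and then $\vep$ small, we obtain
\[
\omega(\rho)\le C\omega_*(\rho/2)+(3J)^{-k}\omega(3J\rho)\qquad\text{for }\rho\le\rho_0.
\]
Iterating up to the scale $\rho_0$ gives $\omega(\rho)\le C\omega_*(\rho/2)+C\rho^2\le C\omega_*(\rho/2)$.
\end{proof}

Consider a blow-up sequence centred at the origin. By the lemma, a subsequence of
\[
\theta_k:=\partial_tu_k/\omega_k,\qquad\omega_k:=\omega(\rho_k),
\]
converges smoothly, away from the limit of the contact sets, to a solution $\Theta\ge0$ of $L_\infty\Theta=0$. This limit has polynomial growth, and is positive at some point of the bulk with $t=-1/4$.

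\section{Classification of singular points}\label{sec:class}

Let the origin be singular. Along a subsequence of any blow-up sequence centred there, $u_k\to p$ and the contact sets converge in the local Hausdorff sense to a set $\{t\le\tau_\infty(x)\}$. By Proposition \ref{prop:semi}, the function $\tau_\infty-A|x|^2$, with values in $[-\infty,0]$, is upper semicontinuous and concave, and it vanishes at $0$. The set $D=\{\tau_\infty>-\infty\}$ is a convex subset of the subspace $H=\{p=0\}$.

\begin{defi}
The limit is \emph{thin} if $\dim D\le n-2$. It is a \emph{slab} if $H$ is a hyperplane and $\tau_\infty\ge0$ on $H$. A singular point is a \emph{thin point} (a \emph{slab point}) if all the limits there are thin (slabs).
\end{defi}

\begin{prop}\label{prop:dich}
Every singular point is a thin point or a slab point.
\end{prop}

We begin with a consequence of concavity.

\begin{lem}\label{lem:disc}
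Let $\dim D=n-1$, let $y$ be in the relative interior of $D$, and let $t<\tau_\infty(y)$. Then there are $s>0$ and affine hyperplanes $H_k\to H$ such that $u_k(\cdot,t)=0$ on $H_k\cap B_s(y)$. Moreover $\Theta\le C\dist(x,H)$ near $(y,t)$.
\end{lem}

\begin{proof}
Let $\tau_k$ be the rescalings of $\tau$. Take a small simplex in $H$ around $y$, with vertices $y_i$ such that $\tau_\infty(y_i)-A|y_i-y|^2>t$. There are $y_i^k\to y_i$ with $\tau_k(y_i^k)-A|y_i^k-y|^2>t$. By concavity, $\tau_k>t$ on the simplex they span. This proves the first claim, which also holds for a slightly larger $t$. The second follows from the boundary Lipschitz estimate for the bounded subsolutions $\theta_k$, which vanish on these flat discs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
The rescaled contact set depends continuously on the scale, so the set of its limits is connected. Thin limits and slabs form disjoint closed classes. So it suffices to show that there is no other limit.

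Suppose there is one. Then $\dim D=n-1\ge1$, and $\tau_\infty(y_0)<t_0$ for some $y_0\in H$ and $t_0\in(-\frac14,0)$. After time $t_0$ the two sides of $H$ are connected through a hole at $y_0$. Hence, for $t>t_0$, we have $\Theta>0$ in the whole bulk and at $y_0$. Fix $t_1\in(t_0,0)$. Since $\tau_\infty(0)=0$, concavity gives a point $y_1\in B_1$ in the relative interior of $D$ with $\tau_\infty(y_1)>t_1$.

Let $S(M)=\min_\Pi\tr_\Pi M$, where the minimum is over all hyperplanes $\Pi$, and set
\[
\mu(\rho)=\inf_{\Omega\cap Q^-_\rho}\frac{S(D^2u)}{\theta}\ \ge-nA.
\]
As $\rho\downarrow0$, $\mu(\rho)$ increases to a limit $\mu_0$. By \eqref{eq:eqs}, $L\,S(D^2u)\ge-C$ in $\Omega$ in the viscosity sense. After rescaling, this source is $O(\rho_k^2)=o(\omega_k)$.

\step{Step 1: $\mu_0<\infty$.}
Suppose not. Apply Lemma \ref{lem:disc} at $(y_1,t_1)$, and take $y_k\in H_k$ with $y_k\to y_1$. Let $\bar u_k$ be the average of the translates of $u_k$ by all vectors of length $s/2$ parallel to $H_k$. Then $\bar u_k(y_k,t_1)=0$.

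We work in $Q_R^-(y_1,t_1)$, with $R^2<t_1-t_0$. For any $M$ and large $k$ we have $\tr_{H_k}D^2u_k\ge M\omega_k\theta_k$. Therefore $\bar u_k\ge u_k$, and $(\bar u_k-u_k)/\omega_k\to\infty$ locally uniformly in the bulk. On the other hand, with $T=A+2$, we have $0\le u_k(\cdot,\cdot+T)-u_k\le C\omega_k$. By \eqref{eq:super}, Lemma \ref{lem:pos} applies to the solution $u_k(\cdot,\cdot+T)$, with $w=\bar u_k-u_k(\cdot,\cdot+T)$ and $N=\omega_k$. It gives $u_k(y_k,t_1+T)=0$, which contradicts \eqref{eq:crit}.

\step{Step 2: the infimum is attained everywhere in the limit.}
Let $\mu_k=\mu(\sqrt{\rho_k})\to\mu_0$ and $W_k=\omega_k^{-1}S(D^2u_k)-\mu_k\theta_k$. On any fixed backward cylinder, $W_k$ is a non-negative supersolution in $\{u_k>0\}$, up to a source $o(1)$. We claim that $W_k\to0$ locally in measure in the bulk, for $t<0$.

Suppose not, and apply the weak Harnack inequality along chains passing through the hole. We find $R>0$ such that, along a subsequence, $W_k$ is bounded below by a positive constant on each compact subset of the bulk in $\overline{Q_R^-}$. For a hyperplane $\Pi$ and small $c'>0$, consider
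\[
w=\omega_k^{-1}\tr_\Pi D^2u_k-(\mu_k+c')\theta_k\ \ge\ W_k-c'\theta_k\ \ge-Cc'.
\]
By Proposition \ref{prop:semi}, $\liminf w\ge0$ at the free boundary. Fix first a compact subset of the bulk with small complement, and then $c'$. Then Lemma \ref{lem:pos} applies with $N=c'$, for all $\Pi$. We get $\mu(R\rho_k/2)\ge\mu_k+c'$, which is impossible for large $k$.

\step{Step 3: conclusion.}
The largest eigenvalue of $D^2p$ is simple. So $S$ is smooth near $D^2p$, with differential $\tr_H$ at that point. Thus $\partial_tW_k\to\Delta_H\Theta-\mu_0\partial_t\Theta$ locally uniformly in the bulk, where $\Delta_H$ is the Laplacian along $H$. By Step 2,
\[
\Delta_H\Theta=\mu_0\,\partial_t\Theta\qquad\text{in the bulk, for }t<0.
\]
Restrict $\Theta$ to hyperplanes parallel to $H$, and let these tend to $H$. A weak limit $\Theta_0$ of the restrictions solves the same equation on $H\times(-\infty,0)$. This is the heat equation, the backward heat equation or Laplace's equation, so $\Theta_0$ is analytic in space for a.e.\ time. But $\Theta_0=0$ near $(y_1,t_1)$ by Lemma \ref{lem:disc}, while $\Theta_0>0$ near $(y_0,t_1)$. This is a contradiction.
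\end{proof}

\section{Analysis of slab points}\label{sec:slab}

In this section we prove the following result.

\begin{prop}\label{prop:slab}
The set of slab points is a countable union of sets having property $(C_q)$ for every $q$.
\end{prop}

\subsection{Decoupling of the two faces}
Let the origin be a slab point. For small $\rho$, the function $u$ is within $o(\rho^2)$ of a polynomial $c_\rho(x\cdot\nu_\rho)^2$ in $Q_{16\rho}$. We orient the vectors $\nu_\rho$ consistently. By Lemma \ref{lem:pos}, $u$ is convex in the direction $\nu_\rho$ in $Q^-_{8\rho}$.

We say that a time $t$ is \emph{separated at scale $\rho$} if the points $\pm\rho\nu_\rho$ lie in different components of $\{u(\cdot,t)>0\}\cap B_{2\rho}$. Let $t_\rho$ be the latest separated time not exceeding $-\rho^{9/4}$, and set
\[
m(\rho)=-t_\rho/\rho^2\ \ge\rho^{1/4}.
\]
Note that $t_{\rho/16}\ge t_\rho$. For any $\delta>0$ and small $\rho$, Lemma \ref{lem:disc} shows that every line parallel to $\nu_\rho$ through $B_{2\rho}$ meets $\Lambda_{-\delta\rho^2}\cap B_{3\rho}$. By convexity on these lines, $m(\rho)\to0$. Convexity also shows that, in $B_\rho$ and for $t\le t_\rho$,
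\[
u=u_++u_-,\qquad u_\pm=u\,\chi_{\{\pm\partial_{\nu_\rho}u>0\}},
\]
where each of $u_\pm$ is a solution.

By Lemma \ref{lem:disc}, every limit $\Theta$ vanishes on $H$ for $t<0$. By odd reflection and the Liouville theorem, it is a caloric polynomial for $L_\infty$ on each side. Being non-negative for all $t<0$, it is there a multiple of $\dist(x,H)$. Since suprema converge, the function $a(\rho)=\rho^{-1}\sup_{Q^-_\rho}\theta$ satisfies $a(2\rho)/a(\rho)\to1$. Together with Lemma \ref{lem:doubling}, this gives
\begin{equation}\label{eq:slow}
a(\rho)\ge c,\qquad\omega(\rho)\le C\rho\,a(\rho),\qquad a(\rho')\le Ca(\rho)\max\{\rho'/\rho,\rho/\rho'\}^{1/10}.
\end{equation}

Let $\rho_j=16^{-j}\rho_0$ with $\rho_0$ small, and write $t_j,m_j,a_j$ for the values at $\rho_j$. We define $u^j_\pm$ in $Q_{\rho_j}$ as follows. It equals $u_\pm$ for $t\le t_j$. For $t>t_j$ it solves the obstacle problem with initial and lateral data $u_\pm(\cdot,t_j)$. The function $u_\pm(\cdot,t_j)$ is a stationary subsolution, and adding $(t-t_j)\rho_ja_j$ to it gives a supersolution. By the comparison principle,
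\[
0\le\partial_tu^j_\pm\le\rho_ja_j,
\]
and $u^j_\pm$ is $o(1)$-flat at the origin at scale $\rho_j$. So Theorem \ref{thm:flat} applies to $u^j_\pm$.

Write $x=(y,x_n)$ with $e_n=\nu_{\rho_0}$. As long as $\nu_{\rho_j}$ stays close to $e_n$, the free boundaries of $u^j_\pm$ are graphs $x_n=g^j_\pm(y,t)$. We call $h^j=g^j_+-g^j_-$ the \emph{thickness}. Following \cite{KN77}, we use the partial Legendre transform
\[
v^j(y,\zeta,t)=\min_{x_n}\big(u^j_\pm(y,x_n,t)-x_n\zeta\big)\qquad\text{for }\pm\zeta>0.
\]
We consider it on $P_j=\{|y|,|\zeta|<c_2\rho_j,\ -c_2^2\rho_j^2<t\le0\}$, for a small constant $c_2$. At the minimum point, $\zeta=\partial_nu^j_\pm$, and for $e\perp e_n$ we have
\begin{equation}\label{eq:leg}
\partial_tv^j=\partial_tu^j_\pm,\qquad\partial_{ee}v^j=\min_{|s|\le1}\partial^2_{e+se_n}u^j_\pm,\qquad v^j=0\ \text{ and }\ \partial_\zeta v^j=-g^j_\pm\ \text{ on }\{\zeta=0^\pm\}.
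\end{equation}
On each side, $v^j$ solves a smooth uniformly parabolic equation which does not depend on $j$. The boundary Lipschitz estimate for $\partial_tu^j_\pm$ gives the first of the bounds
\begin{equation}\label{eq:speed}
0\le\partial_tv^j\le Ca_j|\zeta|,\qquad-\partial_th^j\ge ca_j\qquad\text{in }P_j.
\end{equation}
The second follows from Lemma \ref{lem:doubling} and the Harnack and Hopf inequalities.

The solutions $u^j_\pm$ and $u^{j+1}_\pm$ coincide for $t\le t_j$. By \eqref{eq:tail}, they differ by at most $Ca_j\rho_j^3e^{-c/m_j}$ in $Q^-_{\rho_{j+1}/2}$. The same is then true of their Legendre transforms. The difference of the transforms solves a linear equation with smooth coefficients, and vanishes on $\{\zeta=0\}$. So the Schauder estimates give, on each side,
\begin{equation}\label{eq:diff}
|\DD^k(v^{j+1}-v^j)|\le C_k\,a_j\rho_j^{3-k}e^{-c/m_j}\qquad\text{in }P_{j+1}.
\end{equation}
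In particular, the slopes $\nabla g^j_\pm(0,0)$ vary in total by at most $C\sum a_j\rho_j$, which is small by \eqref{eq:slow}. By induction, $\nu_{\rho_j}$ stays close to $e_n$ for all $j$.

Next we sum \eqref{eq:diff}, using \eqref{eq:slow} and $e^{-c/m}\le Cm^2$. Let
\[
\vep_j=\rho_j^{1/2}+\sup_{\rho\le\rho_0}m(\rho)^2\min\{\rho/\rho_j,\rho_j/\rho\}^{1/2},
\]
which tends to $0$. Summation over the larger scales gives
\begin{equation}\label{eq:D4}
|\DD^4v^j|+\rho_j|\DD^5v^j|\le Ca_j\vep_j/\rho_j\qquad\text{in }P_j.
\end{equation}
By flatness, $h^i(0,0)\to0$ and $\nabla h^i(0,0)\to0$ as $i\to\infty$. So summation over the smaller scales gives $|h^j(0,0)|+\rho_j|\nabla h^j(0,0)|\le Ca_j\vep_j\rho_j^2$. Hence, with $X_j=D^2h^j(0,0)$,
\begin{equation}\label{eq:taylor}
h^j(y,t)=\tfrac12\,y\cdot X_jy+t\,\partial_th^j(0,0)+O(a_j\vep_j\rho_j^2),\qquad X_j\ge-C(m_j+\vep_j)\,a_jI.
\end{equation}
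The last inequality holds because $h^j(\cdot,t_j)\ge0$.

\begin{lem}\label{lem:rate}
We have $m(\rho)\le C\rho^{1/4}$.
\end{lem}

\begin{proof}
Suppose that $m(\bar\rho)/\bar\rho^{1/4}$ is very large. Choose $\rho$ which maximizes $m(\rho)\min\{\rho/\bar\rho,\bar\rho/\rho\}^{1/4}$ up to a factor $2$, and write $m=m(\rho)$. Then $m/\rho^{1/4}$ is very large, so $\rho$ and $m$ are very small. Moreover,
\[
m(\rho')\le2m\max\{\rho'/\rho,\rho/\rho'\}^{1/4}\qquad\text{for all }\rho'\le\rho_0.
\]
Let $j$ be the largest index such that the Legendre variables in $P_j$ cover $Q^-_{20\rho}$. Then $\rho_j\le C\rho$, $m_j\le Cm$ and $\vep_j\le Cm^2$. We write $a=a_j$.

\step{Step 1: $X_j$ has an eigenvalue below $-c\,ma$.}
Suppose not, with $c$ small, and let $t_*=-m\rho^2/2$. By \eqref{eq:speed} and \eqref{eq:taylor}, $h^j\ge4\sigma$ for $|y|\le20\rho$ and $t\le t_*$, where $\sigma=c'ma\rho^2$. So $u^j_++u^j_-$ is a solution there. By \eqref{eq:tail} it differs from $u$ by at most $Ca\rho^3e^{-c/m}$ in $Q^-_{8\rho}(0,t_*)$. Let
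\[
\bar u=u^j_+(y,x_n+\sigma,t)+u^j_-(y,x_n-\sigma,t).
\]
The two terms have disjoint supports, so \eqref{eq:super} applies with $b=C\sigma$. By convexity in $x_n$,
\[
\bar u-u\ge c\,\sigma u/\rho-Ca\rho^3e^{-c/m}.
\]
Lemma \ref{lem:pos}, with $N=c\sigma\rho$, gives $u\le\bar u$ in $Q^-_{4\rho}(0,t_*)$. Thus $u(\cdot,t_*)$ vanishes on the graph of $(g^j_++g^j_-)/2$, and $t_*$ is separated at scale $\rho$. Since $t_\rho<t_*\le-\rho^{9/4}$, this contradicts the definition of $t_\rho$.

\step{Step 2: strict convexity of $u$.}
Let $e$ be a unit eigenvector given by Step 1, and set $\kappa=\frac12\partial_{ee}(g^j_++g^j_-)(0,0)$. At time $t_j$, Proposition \ref{prop:semi}, \eqref{eq:leg} and \eqref{eq:speed} give $\partial_{ee}g^j_+\le Ca$ and $\partial_{ee}g^j_-\ge-Ca$. Together with \eqref{eq:D4} and \eqref{eq:taylor}, this yields $|\kappa|\le Ca$.

For $|s|\le1$ and $b=c''m$ with $c''$ small, consider in $Q^-_{8\rho}$ the function
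\[
w=\partial^2_{e+se_n}u+\kappa\,\partial_nu-b\,\theta.
\]
For $t\le t_j$ we have $u=u^j_++u^j_-$. So \eqref{eq:leg}, \eqref{eq:speed} and \eqref{eq:D4} give
\[
w\ \ge\ \partial_{ee}v^j+\kappa\zeta-b\,\partial_tv^j\ \ge\ \big(-\tfrac12\,e\cdot X_je-Cam^2-Cab\big)|\zeta|\ \ge\ c\,ma|\zeta|\ \ge\ c\,ma\,u/\rho.
\]
For $t>t_j$ we have $w\ge-Ca\rho$ by Proposition \ref{prop:semi}. This region has relative measure at most $Cm$, so it contributes at most $Cm^4a\rho$ to the average in Lemma \ref{lem:pos}. Finally, $Lw\ge-Ca$. Since $m\ge\rho^{1/4}$, the lemma applies with $N=c\,ma\rho$. Hence $w\ge0$ in $\Omega\cap Q^-_{4\rho}$, for all $|s|\le1$.

\step{Step 3: conclusion.}
Now $\rho$, $b$ and $\kappa$ are fixed, and we let $i\to\infty$. By Step 2 and \eqref{eq:leg}, we have $\partial_{ee}v^i+\kappa\zeta\ge b\,\partial_tv^i$ at time $t_i$. Divide by $|\zeta|$, let $\zeta\to0^\pm$, and add the two inequalities. This gives
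\[
-\partial_{ee}h^i(0,t_i)\ge b\,|\partial_th^i(0,t_i)|\ge c\,b\,a_i.
\]
But the left-hand side is at most $C(m_i+\vep_i)a_i=o(a_i)$, by \eqref{eq:D4} and \eqref{eq:taylor}. This is a contradiction.
\end{proof}

\subsection{Singular times as almost critical values}

\begin{proof}[Proof of Proposition \ref{prop:slab}]
Fix a small $\delta>0$. Let $E_i$ be the set of slab points such that, for all $\rho\le1/i$, we have $m(\rho)\le i\rho^{1/4}$ and $u$ is within $\delta\rho^2$ of a polynomial of rank one in $Q_{16\rho}$. By Lemma \ref{lem:rate}, the sets $E_i$ cover all slab points.

Let $0\in E_i$. The right-hand side of \eqref{eq:diff} is now smaller than any power of $\rho_j$. So all the derivatives of $h^j$ are bounded in $P_j$, uniformly in $j$. Also $\partial_th^j\le-c$ by \eqref{eq:speed}. Given a small $r$, choose $j$ such that $\rho_j\le Cr$ and $P_j$ covers $Q^-_{4nAr}$.

Let $z_1=(y_1,x_{1,n},t_1)\in E_i$ satisfy $|z_1|\le r$ and $t_1<0$. By \eqref{eq:crit} at $z_1$, we have $t_1\ge-Ar^2$. Construct the decoupled solutions centred at $z_1$ at the scales $16^{-k}r$, $k\geq0$, using the same direction $e_n$. They satisfy \eqref{eq:diff} with $a_j$ replaced by $C/\rho_j$, and with constants independent of $z_1$. The first of them coincides with $u^j_\pm$ for $t\le t_1-Cr^{9/4}$, so the proof of \eqref{eq:diff} applies to this pair as well. Their thicknesses, and the gradients of these, tend to $0$ at $(y_1,t_1)$. Summing all the differences, we get for small $r$
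\[
|h^j(y_1,t_1)|+|\nabla h^j(y_1,t_1)|\le r^{q+1}.
\]

Let $\psi_0$ be the natural affine map from $(0,1)^n$ onto $(-2r,2r)^{n-1}\times(-2Ar^2,0)$. Apply Lemma \ref{lem:yomdin} to $\Phi=r^{-q-1}(h^j,\nabla h^j)\circ\psi_0$, with $K=q+1$ and $M=C$. We find that the points $(y_1,t_1)$ are covered by a bounded number of maps $\psi=\psi_0\circ\phi$. On each of them, the first derivatives of $h^j\circ\psi$ and the values of $\nabla h^j\circ\psi$ are $O(r^{q+1})$. Since $\partial_th^j\le-c$, the time component of $\psi$ has derivatives $O(r^{q+1})$. This proves $(C_q)$.
\end{proof}

\section{Regular points near a thin point}\label{sec:reg}

The main result of this section says that, in the past of a thin point, the free boundary is smooth at almost the natural scale.

\begin{prop}\label{prop:past}
Let the origin be a thin point, and let $\kappa\in(0,1)$. There is $\gamma\in(0,\kappa)$ such that, for small $\rho$, the solution $u$ is $\frac{\delta_0}2$-flat at scale $\rho^{1+\kappa}$ at every point of $\Gamma\cap\big(B_\rho\times(-\rho^2,-\rho^{2+\gamma})\big)$.
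\end{prop}

\subsection{The linearized equation}
A thin contact set is not seen by the linearized equation, in the following sense.

\begin{lem}\label{lem:remov}
Let $Z$ be a finite union of subspaces of dimension at most $n-2$. Let $v_k$ be uniformly bounded in $B_R\times(-R^2,T_k)$, where $T_k\to T$. Assume that $(|v_k|-b_k)_+$ is a subsolution with source $b_k\to0$. Assume also that, locally uniformly away from $Z\times\R$, the $v_k$ solve linear equations whose coefficients tend to those of $L_\infty$ and whose right-hand sides tend to $0$.

Then a subsequence converges, locally uniformly away from $Z\times\R$, to a solution of $L_\infty v=0$ in the whole of $B_R\times(-R^2,T)$. The suprema of $|v_k|$ over smaller cylinders, up to the time $T_k$, converge to those of $|v|$.
\end{lem}

\begin{proof}
Convergence follows from interior estimates. The set $Z\times\R$ is polar for $L_\infty$, hence removable for bounded solutions. The last claim follows from \eqref{eq:lmp}, as in Section \ref{sec:prel}.
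\end{proof}

\begin{lem}\label{lem:theta}
Let the origin be a thin point, and let $\vep>0$. Then, for small $\rho$,
\[
\theta\ge\rho^\vep\big(u/\rho^2+|\nabla u|/\rho\big)\qquad\text{in }Q_\rho.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:remov}, every limit $\Theta$ is a non-negative entire solution with polynomial growth. By the Harnack inequality it is bounded for $t\le0$, and so it is constant. Thus $\Theta\equiv1$ and $\omega(2\rho)/\omega(\rho)\to1$. In particular $\omega(\rho)\ge\rho^{\vep/2}$ for small $\rho$. Now apply Lemma \ref{lem:pos} in $Q^-_{4\rho}(0,\rho^2)$ to $w=\theta-c\,\omega(\rho)\partial_eu/\rho$, with $N=c\,\omega(\rho)$.
\end{proof}

We say that $z\in\Gamma$ is \emph{$\delta$-thin up to scale $\rho_0$} if, for each $\rho\le\rho_0$, the set $\Lambda\cap Q_\rho(z)$ lies within distance $\delta\rho$ of $Z\times\R$, for some $(n-2)$-plane $Z$ through $x$. For every $\delta$, a thin point is $\delta$-thin up to some scale. The next lemma is a three-scale inequality in the spirit of \cite{Sim83}.

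\begin{lem}\label{lem:three}
Given $\vep\in(0,\frac12)$, there are $\delta,C>0$ with the following property. Let $z,z'$ be $\delta$-thin up to scale $\rho_0\le\delta$. Let either $v=\partial_eu(z+\cdot)$ with $|e|=1$ and $b=1$, or $v=u(z'+\cdot)-u(z+\cdot)$ and $b=|z-z'|$. Then, for $\rho_1\le\rho\le\rho_0$,
\[
\rho^{\vep-2}\|v\|_\rho\le C\big(\rho_1^{\vep-2}\|v\|_{\rho_1}+\rho_0^{\vep-2}\|v\|_{\rho_0}+b\big).
\]
In particular,
\begin{equation}\label{eq:nonsep}
\|u(z'+\cdot)-u(z+\cdot)\|_\rho\le C(\rho_0)\,|z-z'|\,\rho^{2-\vep}\qquad\text{for }\rho\le\rho_0.
\end{equation}
\end{lem}

\begin{proof}
Suppose that the inequality fails with $C=1/\delta=k$. Choose $\rho\in[\rho_1,\rho_0]$ which maximizes the left-hand side. Then $\rho_0/\rho\to\infty$. By Lemma \ref{lem:remov}, the functions $v(\rho x,\rho^2t)/\|v\|_\rho$ subconverge to an entire solution $v_\infty$ with $\|v_\infty\|_1=1$.

We have $\|v_\infty\|_R\le R^{2-\vep}$ for all $R>0$. For $R>\lim\rho_1/\rho$ this is the choice of $\rho$. If that limit is positive, then $v_\infty$ vanishes in the corresponding cylinder. By the Liouville theorem, $v_\infty$ is an affine function of $x$. The bound for small $R$ then forces $v_\infty=0$, a contradiction.

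For \eqref{eq:nonsep}, let $\rho_1\to0$, and use that $\|v\|_{\rho_1}\le C\rho_1^2$ and $\|v\|_{\rho_0}\le C|z-z'|$.
\end{proof}

\subsection{From the slope of $\tau$ to flatness}
It is essential that the next bound is polynomial in $\beta$.

\begin{lem}\label{lem:slope}
There are $\beta_0,C_0>0$ with the following property. Let $z_1\in\Gamma$ and $\beta,\rho\le\beta_0$. Assume that
\begin{enumerate}
\item[(i)] $\theta\ge\beta|\nabla u|/\rho$ in $Q_\rho(z_1)$;
\item[(ii)] $\tau(x_2)-A|x_2-x_1|^2\ge t_1+\beta\rho^2$ for some $x_2\in B_\rho(x_1)$.
\end{enumerate}
Then $u$ is $\delta_0$-flat at $z_1$ at some scale in $[\beta^{C_0}\rho,\rho]$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $C_0=1/\beta_0=k$. We drop the index and translate $z_1$ to the origin. Let $\tilde\tau=\tau-A|x|^2$. The set $\Lambda'=\{\tilde\tau\ge0\}\subset\Lambda_0$ is convex and contains $0$.

By concavity, $\tilde\tau(\beta x_2)\ge\beta^2\rho^2$. By (i), the set $\Lambda'$ therefore contains $B_{\beta^3\rho/4}(\beta x_2)$. Hence
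\begin{equation}\label{eq:cone}
\Lambda'\cap B_{R/8}\ \text{ contains a ball of radius }c\beta^2R,\qquad\text{for }R\le\beta\rho.
\end{equation}
If $x\in\Lambda_{-R^2}\cap B_R$, then $\tilde\tau(x)\ge-CR^2$. Moving from $x$ towards $x_2$ and using concavity, we get
\begin{equation}\label{eq:static}
\dist(x,\Lambda')\le CR^2/(\beta\rho)\le C\beta R,\qquad\text{for }R\le\beta^2\rho.
\end{equation}

\step{Step 1: choice of a scale.}
Let $\mu(R)=\inf_{\Omega\cap Q_R^-}\theta/|\nabla u|$. This quantity increases as $R$ decreases, and $\mu\ge\beta/\rho$ by (i). By its definition, $\tau(x)\ge-|x|/\mu(R)$ near $0$. On the other hand, concavity gives $\tilde\tau(-sx_2)\le-s\beta\rho^2$ for small $s>0$. Thus $\mu\le1/(\beta\rho)$. By the pigeonhole principle there is $R\in[\beta^{2+k/2}\rho,\beta^2\rho]$ with
\begin{equation}\label{eq:pigeon}
\mu(R/4)\le(1+C/k)\,\mu(R).
\end{equation}
Let $\hat u$ be the rescaling of $u$ at scale $R$, and set $\hat\theta=\theta(Rx,R^2t)/(R\mu(R))$. Then $\hat\theta\ge|\nabla\hat u|$ in $Q_1^-$. Since there is no flat scale in $[\beta^k\rho,\rho]$, a subsequence of $\hat u$ converges to a quadratic form $p$.

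\step{Step 2: the contact set fills a hyperplane.}
For $|e|=1$, the function $w_e=\hat\theta-\partial_e\hat u$ is non-negative, and it solves the linearized equation with source $O(R)$. Fix a compact subset $\mathcal K$ of the bulk in $\overline{Q^-_{1/2}}$ whose complement has small measure. Suppose that $w_e\ge c>0$ on $\mathcal K$, for all $e$ and all large $k$. Then Lemma \ref{lem:pos}, applied to $w_e-c'\partial_e\hat u$ with $N=c'$ small, gives $\hat\theta\ge(1+c')|\nabla\hat u|$ in $Q^-_{1/4}$. This contradicts \eqref{eq:pigeon}.

So, along a subsequence, some $w_{e_k}$ tends to $0$ at points of $\mathcal K$, and $e_k\to e$. By the Harnack inequality, $\hat\theta\to\partial_ep$ locally uniformly in $O\times(-1,-\frac14)$, where $O$ is a component of $\{p>0\}\cap B_1$. Hence $\partial_ep\ge|\nabla p|$ in $O$. This forces $p=c(x\cdot e)^2$, and $O$ is a half-ball. Take $e=e_n$.

Every $y\in B_{1/2}\cap\{x_n=0\}$ is a limit of zeros of $\hat u(\cdot,-\frac34)$. Otherwise $\hat\theta$ would solve the equation in $B_s(y)\times(-\frac34,0)$, for some $s>0$ and along a subsequence. By the Harnack inequality it would be bounded below near $(y,-\frac12)$. This is impossible, since $\partial_np$ vanishes on $\{x_n=0\}$.

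\step{Step 3: conclusion.}
By Step 2 and \eqref{eq:static}, the convex set $\Lambda'/R$ comes within $o(1)$ of every point of $B_{1/2}\cap\{x_n=0\}$. In $B_1$ it lies in the strip $\{|x_n|\le o(1)\}$. So, over the disc of radius $\frac13$, it is the region between a convex graph and a concave graph, and their slopes are $o(1)$ on the disc of radius $\frac14$.

The difference $h\ge0$ of these graphs is concave. By \eqref{eq:cone} it is at least $c\beta^2$ at some point of the disc of radius $\frac18$, and therefore $h(0)\ge c\beta^2$. Thus, with $\ell=h(0)R$, the set $\Lambda'\cap B_\ell$ contains a ball of radius $\ell/4$. By Lemma \ref{lem:thick} there is a flat scale between $c\beta^2R\ge\beta^k\rho$ and $\rho$. This is a contradiction.
\end{proof}

\subsection{A lower bound for the slope}

\begin{proof}[Proof of Proposition \ref{prop:past}]
Let $\gamma=\kappa/(10+10C_0)$. Let $z_1\in\Gamma$ satisfy $|x_1|<\rho$ and $\rho^{2+\gamma}<-t_1<\rho^2$. By Lemma \ref{lem:slope} and Theorem \ref{thm:flat}, it is enough to check (i) and (ii) with $\beta=\rho^{4\gamma}$. Lemma \ref{lem:theta} gives $\theta\ge\rho^{\gamma-1}|\nabla u|$ in $Q_{2\rho}$, and hence (i).

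\step{Step 1: almost invariant directions.}
Let $V$ be the subspace of the vectors $e\in\R^n$ with $\|\partial_eu\|_R=O(R^{2-\gamma})$ as $R\to0$. We use Lemma \ref{lem:three} with $\vep=\gamma$. It shows that if $R^{\gamma-2}\|\partial_eu\|_R$ is large at one scale, then it is large at all smaller scales. By compactness, this quantity tends to infinity as $R\to0$, uniformly for unit vectors $e\in V^\perp$.

For such $e$ and small $R$, the same lemma gives $\|\partial_eu\|_{sR}\le Cs^{2-\gamma}\|\partial_eu\|_R$ for $1\le s\le\rho_0/R$. By Lemma \ref{lem:remov} and the Liouville theorem, every limit of $\partial_eu(Rx,R^2t)/\|\partial_eu\|_R$, as $R\to0$ and $e$ varies, is an affine function $l(x)$ with $\|l\|_1=1$.

We claim that $l(0)=0$. Otherwise, Lemma \ref{lem:pos} would give $\theta\le C_R|\partial_eu|\le C_R'(|x|+|t|^{1/2})$ in a backward neighbourhood of the origin, which contradicts Lemma \ref{lem:theta}. So $l$ is linear. It follows that $\|\partial_eu\|_{R/2}/\|\partial_eu\|_R\to\frac12$ uniformly, and hence
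\begin{equation}\label{eq:lower}
\|\partial_eu\|_R\ge R^{1+\gamma}\qquad\text{for small }R\text{ and all unit }e\in V^\perp.
\end{equation}

Let $Y_R$ be the Hessian $D^2u$ at a point as in the definition of $\omega_*(R)$. By interior estimates, $|Y_Re''|\le CR^{1-\gamma}|e''|$ for $e''\in V$. For unit $e\in V^\perp$, the vectors $R\,Y_Re/\|\partial_eu\|_R$ converge to $\nabla l$, so $|Y_Re|\ge R^\gamma/2$. As $Y_R$ is symmetric, the $V$-component of $Y_Re$ is $o(|Y_Re|)$. Hence $Y_R$, followed by the orthogonal projection onto $V^\perp$, is an isomorphism of $V^\perp$. Consequently, \emph{for every unit vector $\xi\in V^\perp$ and small $R$ there is a unit vector $e\in V^\perp$ such that}
\begin{equation}\label{eq:linear}
\partial_eu=\|\partial_eu\|_R\,\big(\xi\cdot x/R+o(1)\big)\qquad\text{in }Q_R,\text{ outside a set of relative measure }o(1).
\end{equation}
The errors are uniform in $\xi$.

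Write $x_1=x'+x''$ with $x'\in V^\perp$ and $x''\in V$. By the definition of $V$, and by interpolation with the bound on $D^2u$,
\begin{equation}\label{eq:transl}
|u(x''+\cdot,\cdot)-u|\le C\rho^{3-\gamma},\qquad|\nabla u(x''+\cdot,\cdot)-\nabla u|\le C\rho^{(3-\gamma)/2}\qquad\text{in }Q_{8\rho}.
\end{equation}

\step{Step 2: the case $|x'|^2\le|t_1|/(4A)$.}
Since $u(0,0)=0$ and $\theta\ge\rho^{\gamma-1}|\nabla u|$, the function $u(\cdot,t_1/4)$ vanishes in $B_s$, where $s=\rho^{1+2\gamma}/4$. By \eqref{eq:transl} it is at most $C\rho^{3-\gamma}=o(s^2)$ in $B_s(x'')$. By \eqref{eq:nondeg}, $u(x'',t_1/4)=0$. Thus $\tau(x'')-A|x'|^2\ge t_1+|t_1|/2$, and (ii) holds with $x_2=x''$.

\step{Step 3: the case $|x'|^2>|t_1|/(4A)$.}
Let $R=4(|x'|+|t_1|^{1/2})$. Then $\rho^{1+\gamma/2}\le R\le8\rho$ and $|x'|\ge cR$. Take $e$ as in \eqref{eq:linear} with $\xi=x'/|x'|$, and set $N=\|\partial_eu\|_R$. By \eqref{eq:lower}, the gradient error in \eqref{eq:transl} is $o(N)$. So in $Q_{cR}(z_1)$ we have $|\partial_eu|\le2N$ everywhere, and $\partial_eu\ge cN$ outside a set of relative measure $o(1)$.

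As $\theta$ is bounded and $N\gg R^2$, Lemma \ref{lem:pos} gives $\partial_eu\ge c'N\theta$ in $Q_{c'R}(z_1)$. Thus $u(x_1-se,\,t_1+c'Ns)=0$ for $0\le s\le c''R$. Recall that $N\le CR$. Taking $s=cN$ with $c$ small, and $x_2=x_1-se$, we get
\[
\tau(x_2)-A|x_2-x_1|^2-t_1\ge cN^2\ge cR^{2+2\gamma}\ge\rho^{2+4\gamma}.
\]
This is (ii).
\end{proof}

\section{Analysis of thin points}\label{sec:thin}

We now prove the remaining covering property.

\begin{prop}\label{prop:thin}
For each integer $q\ge2$, the set of thin points is a countable union of sets having property $(C_q)$.
\end{prop}

We fix the parameters
\[
d=n+1,\qquad K=4dq,\qquad\vep=\frac1{16q},\qquad\kappa=\frac1{100q}.
\]
Let $\delta$ be given by Lemma \ref{lem:three}, and let $E$ be the set of thin points which are $\delta$-thin up to a given scale $1/i\le\delta$. These sets cover all thin points, so it suffices to prove $(C_q)$ for $E$. Let $0\in E$, and let $\gamma$ be given by Proposition \ref{prop:past}. For small $r$ set
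\[
E_r=\{z\in E:|z|\le r\},\qquad\eta=r^{1/2},\qquad\rho_*=r^{1/(10K+5)}.
\]
We consider only scales $\rho\in[r^{2q},\rho_*]$. For these, $\rho^\vep\ge r^{1/8}$ and $\rho^\kappa\ge r^{1/50}$. By \eqref{eq:nonsep},
\begin{equation}\label{eq:close}
\|u(z+\cdot)-u\|_\rho\le\eta\rho^2\qquad\text{for all }z\in E_r.
\end{equation}

\subsection{Charts}
Let $\mathcal C_\rho=B_\rho\times(-\rho^2,-\rho^{2+\gamma/2})$. Given a $C^K$ map $\psi=(\psi_x,\psi_t):(0,1)^d\to\R^{n+1}$, we write
\[
U(z;s)=u(\psi(s)+z),\qquad v_\alpha=\partial_s^\alpha U\quad\text{in }\{U>0\}.
\]

\begin{defi}
The map $\psi$ is a \emph{$\rho$-chart} if its image meets $E_r$ and, for $1\le|\alpha|\le K$ and all $s$,
\[
|\partial^\alpha\psi|\le r,\qquad|v_\alpha|\le\eta\rho^2\quad\text{in }\mathcal C_\rho\cap\{U>0\}.
\]
\end{defi}

For a $\rho$-chart we have $|\psi|\le Cr$. Integrating the first derivatives in $s$ and using \eqref{eq:close}, we also get $|U-u|\le C\eta\rho^2$ in $\mathcal C_\rho$.

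We shall often \emph{subdivide} a map. This means that we cover $(0,1)^d$ by $CM^d$ open cubes of side $1/M$, and rescale each of them to the unit cube. This divides all the bounds on derivatives in $s$ by at least $M$. We always discard the maps whose image misses $E_r$.

Let $\lambda$ be a large constant. For each $\rho$, choose a point $x_*$ as in the definition of $\omega_*(\rho/\lambda)$. With $e_0=0$ and $c$ small, set
\[
z_i=\big(x_*+c(\rho/\lambda)e_i,\,-(\rho/\lambda)^2\big),\qquad i=0,\dots,n.
\]
For small $r$ these points lie in $\mathcal C_\rho$, and $u(z_i)\ge c(\rho/\lambda)^2$.

\begin{lem}\label{lem:step}
There is $C_1$, independent of $\lambda$, such that the following holds for each large $\lambda$ and all $r$ small enough. For every $\rho$-chart, every $s$ and $1\le|\alpha|\le K$,
\[
\sup_{\mathcal C_{\rho/\lambda}\cap\{U>0\}}|v_\alpha|\le C_1\Big(\eta(\rho/\lambda)^2+\max_i|v_\alpha(z_i;s)|\Big).
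\]
\end{lem}

\begin{proof}
Fix $s$, and let $\ell=\rho^{1+\kappa}$.

\step{Step 1: the free boundary of $U$ is smooth at scale $\ell$.}
The function $|U-u|$ is a bounded subsolution with source $Cr$. Apply \eqref{eq:tail} from the time $-2\rho^{2+\gamma/2}$. The tail term is smaller than any power of $r$, so
\[
|U-u|\le C\eta\rho^2\qquad\text{in }Q^-_{\rho/2}.
\]
Let $\sigma=\eta^{1/2}\rho^2$. By Lemma \ref{lem:theta},
\[
U-u(\cdot,\cdot-\sigma)\ \ge\ \sigma\rho^{\vep-2}\,u(\cdot,\cdot-\sigma)-C\eta\rho^2.
\]
Since $\sigma\rho^\vep\ge r^{3/8}\rho^2$, Lemma \ref{lem:pos} applies to the solution $u(\cdot,\cdot-\sigma)$, with $N=c\sigma\rho^\vep$. It gives
\begin{equation}\label{eq:incl}
U\ge u(\cdot,\cdot-\sigma)\qquad\text{in }Q^-_{\rho/4}.
\end{equation}

Let $z$ be a free boundary point of $U$ in $B_{\rho/8}\times(-\rho^2/64,-2\rho^{2+\gamma})$. By \eqref{eq:incl}, $u(x,t-\sigma)=0$. By \eqref{eq:nondeg} for $U$, the function $u(\cdot,t)$ is positive somewhere in $B_{\sqrt\sigma}(x)$. So there is $z'\in\Gamma\cap\overline{Q_{\sqrt\sigma}(z)}$. Now $\sigma=o(\ell^2)$, $\eta\rho^2=o(\ell^2)$ and $\ell^2=o(\rho^{2+\gamma})$. By Proposition \ref{prop:past}, $U$ is $\delta_0$-flat at $z'$ at scale $\ell$.

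Let $W=B_{\rho/10}\times(-\rho^2/100,-3\rho^{2+\gamma})$. Theorem \ref{thm:flat} and interior estimates give $|\DD^kU|\le C_k\ell^{2-k}$ in $W\cap\{U>0\}$ for $k\ge2$, up to the free boundary. Each $v_\beta$ is a combination, with bounded coefficients, of derivatives of $U$ of order at most $K$ in $(x,t)$. So we have the rough bounds
\begin{equation}\label{eq:rough}
\ell^{J-2}|D_x^Jv_\beta|\le C_J\,\ell^{-2K}\le C_J\,r^{-6qK}\qquad\text{for all }J\ge0.
\end{equation}

\step{Step 2: the $v_\alpha$ almost solve the linearized Dirichlet problem.}
Let $W_k=W\cap\{|x|<2^{-k-4}\rho\}$, and let $L_U$ be the linearized operator of $U$. We prove by induction on $k=|\alpha|$ that
\begin{equation}\label{eq:ind}
\begin{cases}
|v_\alpha|\le2\eta\rho^2,\quad|L_Uv_\alpha|\le C\eta^{3/2}&\text{in }W_{2k}\cap\{U>0\},\\
|v_\alpha|\le C\eta^{3/2}\rho^2&\text{on }W_{2k}\cap\partial\{U>0\}.
\end{cases}
\end{equation}
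Assume that this holds for $1\le|\beta|<k$. At a fixed time, each point of $W_{2k-1}\cap\overline{\{U>0\}}$ lies in a closed ball of radius $c\ell$ whose interior is contained in $W_{2k-2}\cap\{U>0\}$. On this ball, interpolate between \eqref{eq:rough}, with $J$ large, and the bound $\ell^{-2}|v_\beta|\le2\eta\rho^{-2\kappa}\le2\eta^{0.9}$. This gives
\begin{equation}\label{eq:interp}
\ell^{j-2}|D_x^jv_\beta|\le\eta^{3/4}\qquad\text{for }0\le j\le2K,\quad1\le|\beta|<k.
\end{equation}

Apply $\partial_s^\alpha$ to the equation $\partial_tU=G(D^2U,x+\psi_x(s))$. We find that $L_Uv_\alpha$ is a sum of terms with bounded coefficients. Each term either contains a derivative of $\psi$, or is a product of at least two factors $D^2v_\beta$ with $1\le|\beta|<k$. Since $r=\eta^2$, we obtain $|L_Uv_\alpha|\le C\eta^{3/2}$.

For the boundary values, fix $t$ and a direction $\nu$ of flatness. In the variables $(x,s)$, the free boundary is the hypersurface $\{\partial_\nu U=0\}$, and $\partial_{\nu\nu}U\ge c$ on it. The vector fields
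\[
T_i=\partial_{s_i}-\frac{\partial_\nu\partial_{s_i}U}{\partial_{\nu\nu}U}\,\partial_\nu
\]
are tangent to this hypersurface, and $\partial_{s_i}U$ vanishes on it. So $T_{i_1}\cdots T_{i_{k-1}}\partial_{s_{i_k}}U=0$ there. Expanding, we write $v_\alpha$ on the free boundary as a sum of products. Each product has at least two factors $\partial_\nu^jv_\beta$, with $1\le|\beta|<k$ and $j\le2K$. Its other factors are derivatives $\partial_\nu^jU$ and negative powers of $\partial_{\nu\nu}U$. This identity is invariant under scaling, so \eqref{eq:interp} gives $|v_\alpha|\le C\eta^{3/2}\ell^2$ on the free boundary. (For $k=1$ the boundary value is zero.)

Thus $(|v_\alpha|-C\eta^{3/2}\rho^2)_+$, extended by zero to $\{U=0\}$, is a subsolution with source $C\eta^{3/2}$ in $W_{2k-1}$. For $t<-\rho^{2+\gamma/2}$ it is at most $\eta\rho^2$, because $\psi$ is a $\rho$-chart. By \eqref{eq:rough} it is bounded by a power of $1/r$. So \eqref{eq:tail} gives the first bound in \eqref{eq:ind}, and the induction is complete.

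\step{Step 3: passing to the limit.}
Fix $\lambda$, and consider any sequence of charts, scales and parameters $s$ with $r\to0$. The rescalings of $U$ and $u$ at scale $\rho$ have the same limit $p$. By \eqref{eq:incl}, the contact sets of $U$ concentrate on the thin limit of those of $u$. By \eqref{eq:ind} and Lemma \ref{lem:remov}, the functions $v_\alpha(\rho x,\rho^2t)/(\eta\rho^2)$ subconverge to a solution of $L_\infty v=0$ in $Q^-_{c_K}$, with $|v|\le2$. Here $c_K$ does not depend on $\lambda$.

In $Q^-_{2/\lambda}$, the function $v$ is within $C\lambda^{-2}$ of an affine function of $x$. Such a function is controlled by its values at the limits $\bar z_i$ of the rescaled points $z_i$, which lie in the bulk. Hence
\[
\sup_{Q^-_{1/\lambda}}|v|\le C\big(\lambda^{-2}+\max_i|v(\bar z_i)|\big),
\]
with $C$ independent of $\lambda$. For small $r$ we have $\mathcal C_{\rho/\lambda}\subset W_{2K}$. Since suprema converge, the lemma follows with $C_1=2C$.
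\end{proof}

\subsection{Counting the charts}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
\step{Step 1: the first scale.}
Let $\psi$ map $(0,1)^d$ affinely onto $(-2r,2r)^d$. By Proposition \ref{prop:past} at the scale $2\rho_*$ and Theorem \ref{thm:flat}, the derivatives of $u$ of order at most $K$ are bounded by $\rho_*^{-4K}$ in $(\psi(s)+\mathcal C_{\rho_*})\cap\Omega$. So $|v_\alpha|\le Cr\rho_*^{-4K}\le\eta\rho_*^2$ in $\mathcal C_{\rho_*}$. After one subdivision, $E_r$ is covered by a bounded number of $\rho_*$-charts.

\step{Step 2: from $\rho$ to $\rho/\lambda$.}
Given a $\rho$-chart $\psi$, define
\[
\Phi(s)=\frac{\big(U(z_i;s)-u(z_i)\big)_{i=0,\dots,n}}{\eta(\rho/\lambda)^2}.
\]
As $U(z_i;s)>0$, the map $\Phi$ is of class $C^K$, and its derivatives of order $K$ are bounded by $\lambda^2$. By \eqref{eq:close} at the scale $2\rho/\lambda$, we have $|\Phi(s)|_\infty\le4$ whenever $\psi(s)\in E_r$. Lemma \ref{lem:yomdin}, applied to $\Phi/4$, covers these values of $s$ by $C\lambda^{2d/K}$ maps $\phi$.

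The compositions $\psi\circ\phi$ satisfy the bounds of a $\rho$-chart up to a constant factor, and $\|\Phi\circ\phi\|_{C^K}\le C$. These constants do not depend on $\lambda$. After a subdivision we obtain $\rho$-charts which satisfy, in addition,
\[
|v_\alpha(z_i;s)|\le\eta(\rho/\lambda)^2\qquad\text{for }1\le|\alpha|\le K.
\]
By Lemma \ref{lem:step} and a second subdivision, by the factor $2C_1$, they become $(\rho/\lambda)$-charts.

So the points of $E_r$ in the image of $\psi$ are covered by $C\lambda^{2d/K}=C\lambda^{1/(2q)}$ charts at the scale $\rho/\lambda$, where $C$ is independent of $\lambda$. We now fix $\lambda$ so large that this number is at most $\lambda^{1/q}$.

\step{Step 3: the last scale.}
Iterate Step 2 down to a scale $\rho\in(r^{q+1}/\lambda,\,r^{q+1}]$. Then $E_r$ is covered by at most $C\rho^{-1/q}\le r^{-2}$ charts at the scale $\rho$.

Let $\psi$ be one of them. Take $z$ as in the definition of $\omega_*(\rho/2)$, so that $z\in\mathcal C_\rho$. By Lemma \ref{lem:theta}, $\theta(z)\ge c\rho^\vep\ge cr^{1/8}$. Interior estimates for $U-u$ near $z$ give $|\partial_tU-\theta|\le C\eta$ and $|\nabla U|\le C\rho$ at $z$. Since
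\[
\partial_{s_i}U=\partial_tU\,\partial_i\psi_t+\nabla U\cdot\partial_i\psi_x,
\]
we conclude that $|\partial_i\psi_t|\le C\rho^{-\vep}(\eta\rho^2+r\rho)\le\rho$. Hence the times in each chart lie in an interval of length $d\rho\le r^q$. This proves $(C_q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cover $\Gamma$ by countably many neighbourhoods as in Proposition \ref{prop:semi}, and fix $q\ge2$. By Propositions \ref{prop:dich}, \ref{prop:slab} and \ref{prop:thin}, the singular set is a countable union of sets $E$ with property $(C_q)$. Splitting each of them further, we may assume that the covering in $(C_q)$ exists for all $z_0\in E$ and all $r\le r_0$.

Divide $E$ into $Cr^{-n-1}$ sets of diameter at most $r$. In each of them choose a point $z_0$ whose time is within $r^q$ of the supremum of the times in that set. By $(C_q)$, the times of $E$ are covered by $Cr^{-n-3}$ intervals of length $r^q$. So they form a set of upper box dimension at most $(n+3)/q$.

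It follows that the packing dimension of $\mathcal S$, and hence its Hausdorff dimension, is at most $(n+3)/q$. Letting $q\to\infty$ proves the first claim. If $t\notin\mathcal S$, then all the free boundary points at time $t$ are regular, and the second claim follows from Theorem \ref{thm:flat}.
\end{proof}

\appendix
\section{}

We recall how Lemma \ref{lem:yomdin} follows from the Yomdin--Gromov algebraic lemma \cite{Gro87}, \cite[Theorem 1]{BN21}. The latter states that a semialgebraic set $X\subset[-1,1]^k$ of dimension at most $d$ is the union of the images of finitely many maps $(0,1)^d\to X$ of $C^K$ norm at most $1$. The number of maps is bounded in terms of $k$, $K$ and the number and degrees of the polynomials defining $X$, independently of their coefficients.

\begin{proof}[Proof of Lemma \ref{lem:yomdin}]
Cover $(0,1)^d$ by $CM^{d/K}$ open subcubes of side $M^{-1/K}$, and rescale each of them to the unit cube. This reduces the proof to the case $M=1$. Let $P$ be the Taylor polynomial of $\Phi$ of degree $K-1$ at the centre of the cube. Then $\|\Phi-P\|_{C^K}\le C'$, so $\{|\Phi|_\infty\le1\}\subset\{|P|_\infty\le C'+1\}$. Apply the algebraic lemma to
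\[
X=\Big\{\Big(s,\frac{P(s)}{C'+1}\Big):\ s\in(0,1)^d,\ |P(s)|_\infty\le C'+1\Big\}.
\]
The first components $\phi$ of the resulting maps satisfy $\|\phi\|_{C^K}\le1$ and $\|P\circ\phi\|_{C^K}\le C'+1$. By the chain rule, $\Phi\circ\phi=P\circ\phi+(\Phi-P)\circ\phi$ is bounded in $C^K$.
\end{proof}

\end{document}
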